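\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Wave breaking for linearly degenerate systems]{Wave breaking for linearly degenerate systems of conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Majda conjectured that a smooth solution of a totally linearly degenerate system of conservation laws remains smooth as long as it stays in a compact set of states. We disprove this conjecture. By following each characteristic through the waves that cross it, we construct a strictly hyperbolic $3\times3$ system with the constant speeds $-1$, $0$, $1$, and an open set of smooth data for which the solution stays bounded while its gradient blows up. We also give a strictly hyperbolic, totally linearly degenerate $4\times4$ system with a strictly convex entropy, and a bounded entropy solution whose total variation becomes infinite in finite time.
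\end{abstract}

\maketitle

\section{Introduction}

This paper concerns systems of conservation laws
\begin{equation}\label{CL}
 u_t+f(u)_x=0,
\end{equation}
where $u=u(t,x)$ takes values in an open set $\mathcal U\subset\R^n$ and $f\colon\mathcal U\to\R^n$ is smooth. We assume strict hyperbolicity, so that $Df(u)$ has real eigenvalues $\lambda_1(u)<\dots<\lambda_n(u)$ with eigenvectors $r_i(u)$. The system is \textit{totally linearly degenerate} if
\begin{equation}\label{LD}
 r_i(u)\cdot\nabla\lambda_i(u)=0\qquad\text{for all }u\in\mathcal U\text{ and all }i,
\end{equation}
that is, if no wave influences its own speed. The Chaplygin gas and the Born--Infeld equations are the best known models with this property, see \cite{Brenier}.

\subsection{Singularity formation}
A smooth solution of \eqref{CL} can break down in two ways \cite{Majda}. Either its values leave every compact subset of $\mathcal U$, or they do not and $u_x$ becomes unbounded. We call the second alternative \textit{wave breaking}.

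Its usual cause is visible in the equations of Lax \cite{Lax} and John \cite{John}. If $u_x=\sum_iw_ir_i(u)$, then
\begin{equation}\label{John}
 (\partial_t+\lambda_i\partial_x)w_i=-(r_i\cdot\nabla\lambda_i)\,w_i^2+\sum_{j\ne k}\gamma_{ijk}(u)\,w_jw_k
\end{equation}
with smooth coefficients $\gamma_{ijk}$. This is a forced Riccati equation along the $i$th characteristic, and \eqref{LD} removes the Riccati term. Majda \cite[Chapter 3]{Majda} conjectured that totally linearly degenerate systems admit no wave breaking: \textit{a smooth solution can be continued as long as its values remain in a compact subset of $\mathcal U$.}

For two equations written in Riemann invariants this had been shown by Rozhdestvenskii and Sidorenko \cite{RS}. Li, Peng, Yang and Zhou \cite{LPYZ} and Qu \cite{Qu} verified the conjecture for classes of systems with a diagonal or block structure. For general systems, smooth data of small total variation give global smooth solutions, see Bressan \cite{Bressan88} and also \cite{LZK}. The known instabilities, such as those in \cite{JMR,Young,NS}, involve growing amplitudes or discontinuous solutions, and do not contradict the conjecture. To our knowledge it has remained open for every $n\ge3$.

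There is a related question for weak solutions. Jenssen \cite{Jenssen} and Baiti and Jenssen \cite{BJ} found strictly hyperbolic systems for which the total variation blows up in finite time. These examples have no strictly convex entropy, and it has been asked whether such an entropy prevents the blow-up, see \cite{Bressan11}. For the $p$-system, blow-up has been obtained for front tracking approximations \cite{BCZ} and for solutions built by convex integration \cite{Krupa}.

\subsection{Wave breaking through crossing waves}
Crossing waves also appear in the work of Galtung and Grunert \cite{GG} on the equation $u_{tt}=c(u)(c(u)u_x)_x$. They follow one characteristic and use the label of the crossing family as the variable of integration. The forcing then turns into the flux of the other family through that characteristic. Only this flux has to be compared with a threshold, however large the forcing is pointwise. In their setting the flux is bounded by the energy, and the Riccati term causes the breaking.

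Under \eqref{LD} the crossing waves are the only source of growth, and breaking requires their flux to be unbounded (Lemma~\ref{lem:flux}). We design a system in which this happens. For some crossings we compute the integrated forcing and find that it produces a new, steeper wave. For all other crossings we show that it stays below the threshold at which the system reacts. The results are as follows.
\begin{itemize}
\item \textbf{Majda's conjecture is false.} There is a smooth $f\colon\R^3\to\R^3$, with bounded derivatives of all positive orders, such that $Df(u)$ has the eigenvalues $-1,0,1$ for every $u\in\R^3$. For all smooth data in a $C^2$ neighborhood of a certain compactly supported function, the solution stays bounded while $\|u_x(t)\|_\infty$ grows like $(T-t)^{-1}$.
\item \textbf{A convex entropy does not bound the total variation.} There is a strictly hyperbolic, totally linearly degenerate $4\times4$ system with a strictly convex entropy on a convex set of states, and data of bounded variation, for which the entropy solution is unique and bounded, while its total variation blows up in finite time.
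\end{itemize}
The precise statements are Theorems~\ref{thm:main} and~\ref{thm:entropy}. Section~\ref{sec:examples} also extends the first result to all $n\ge3$ and all space dimensions.

Two ideas enter the first construction. One is to let a solution build a smaller copy of itself, as in Tao \cite{Tao}. The other is to let three unknowns influence each other cyclically, although their dependence is triangular at each single state. A Boolean version of this appears in \cite{BW}, and systems that are triangular in a fixed order were used in \cite{Young,Jenssen}. The second construction uses the reflection pattern of \cite{Jenssen}.

We do not claim that the $3\times3$ system has a convex entropy, and the data in the second result have two jumps. Whether smooth solutions can break when \eqref{LD} is combined with a convex entropy, or with an analytic $f$, is not decided here.

\section{Background}\label{sec:back}

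Consider first the linear system $\partial_tu_i+\lambda_i\partial_xu_i=0$ with $(\lambda_1,\lambda_2,\lambda_3)=(-1,0,1)$. We label its backward, stationary and forward characteristics by
\begin{equation*}
 a=-x-t,\qquad y=2x,\qquad b=x-t.
\end{equation*}
Then $y=b-a$ and $t=-\frac12(a+b)$, so $a$ and $b$ decrease with time. Any two of the labels can serve as coordinates. In the coordinates $(a,b)$ we have
\begin{equation}\label{dx}
 \partial_x=\partial_t+2\partial_b=-\partial_t-2\partial_a.
\end{equation}
The solutions of the linear system are the \textit{free waves} $(A(a),Y(y),B(b))$.

Our nonlinear system will have the form
\begin{equation}\label{sys}
 \partial_tu_i+\partial_x\big(\lambda_iu_i+g_i(u)\big)=0,\qquad i=1,2,3.
\end{equation}
We therefore need the response to a source $\Gamma\in C_c^\infty(\R^2)$. The solution of $(\partial_t+\lambda_i\partial_x)e_i=-\partial_x\Gamma$ that vanishes in the distant past is
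\begin{equation}\label{emit}
 e_i(t,x)=-\partial_x\int_{-\infty}^t\Gamma\big(s,x-\lambda_i(t-s)\big)\,ds.
\end{equation}
We call it the \textit{$i$-wave emitted by $\Gamma$}. On each $i$-characteristic it vanishes until the support of $\Gamma$ is reached. After the characteristic has passed the support, $e_i$ equals, for $i=1,2,3$ respectively,
\begin{equation}\label{profiles}
\begin{gathered}
 E_1(a)=\frac12\frac{d}{da}\int\Gamma\,db,\qquad
 E_2(y)=-2\frac{d}{dy}\int\Gamma\big|_{b=a+y}\,da,\\
 E_3(b)=-\frac12\frac{d}{db}\int\Gamma\,da.
\end{gathered}
\end{equation}
Moreover, \eqref{dx} gives two ways of writing the $2$-wave,
\begin{equation}\label{weak}
 e_2=-\Gamma-2\int_{-\infty}^t\partial_b\Gamma(s,x)\,ds=\Gamma+2\int_{-\infty}^t\partial_a\Gamma(s,x)\,ds.
\end{equation}
Thus a source that is very thin in one of the variables $a$, $b$, and varies moderately in the other, leaves only a weak wave behind, even though $\partial_x\Gamma$ is large.

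We close this section with the analogue of the estimate in \cite{GG} for general systems. It shows what a counterexample has to achieve.

\begin{lemma}\label{lem:flux}
Assume \eqref{LD}. Let $u$ be a smooth solution of \eqref{CL} on $[0,T)\times\R$ with values in a compact subset of $\mathcal U$, and let $u_x(0,\cdot)$ be bounded. If
\begin{equation*}
 \int_0^T\sum_{j\ne i}w_j^2\,dt\le J
\end{equation*}
along every $i$-characteristic and for every $i$, then $u_x$ is bounded on $[0,T)\times\R$.
\end{lemma}

\begin{proof}
Take the $r_i$ of unit length and put $m^2=\sum_{j\ne i}w_j^2$. By \eqref{John}, $|\frac{d}{dt}w_i|\le Cm|w_i|+Cm^2$ along an $i$-characteristic. Gronwall's inequality gives $|w_i|\le(|w_i(0)|+CJ)e^{C\sqrt{TJ}}$.
\end{proof}

\section{Construction of wave breaking}\label{sec:main}

The mechanism has two steps. A $1$-wave and a $3$-wave cross and emit a $2$-wave. This wave then meets each of its parents a second time. The two meetings emit a new $1$-wave and a new $3$-wave, which have the same height as the old ones, are much thinner, and run towards each other.

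We start with the profiles. Let $(L_1,L_2,L_3)=(20,4,30)$, let $\delta_2=\frac1{16}$, and let $\delta_1,\delta_3\in(0,\frac1{16}]$ be chosen below. For each $i$ take an even $\beta_i\in C_c^\infty(-\delta_i,\delta_i)$ with $\beta_i\ge0$ and $\int\beta_i=1$. Take also an odd $\phi_i\in C_c^\infty(\R)$ such that, for $s\ge0$,
\begin{equation*}
 0\le\phi_i(s)\le s,\qquad\phi_i(s)=s\ \text{ on }[\tfrac12,L_i],\qquad\phi_i(s)=0\ \text{ outside }[\tfrac14,L_i+\delta_i].
\end{equation*}
The function $\Psi_i(s)=\int_{-\infty}^s\phi_i$ is even and supported in $|s|\le L_i+\delta_i$. The function $\Phi_i=\beta_i*\phi_i$ is odd, and for $s\ge0$ it satisfies $0\le\Phi_i(s)\le s$ and
\begin{equation}\label{Phi}
 \Phi_i(s)=s\ \text{ on }[\tfrac9{16},L_i-\delta_i],\qquad
 \Phi_i(s)=0\ \text{ outside }[\tfrac3{16},L_i+2\delta_i].
\end{equation}
We call $[\frac9{16},L_i-\delta_i]$ the \textit{ramp} and $[L_i-\delta_i,L_i+2\delta_i]$ the \textit{flank} of $\Phi_i$.

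For $0<\theta\le10^{-3}$ we define the nonlinearity in \eqref{sys} by
\begin{equation}\label{g}
\begin{aligned}
 g_1(u)&=2\,\beta_1\Big(\frac{u_3-1}\theta\Big)\,\Psi_1\Big(\frac{u_2-1}\theta\Big),\\
 g_2(u)&=-\tfrac12\,\beta_2(u_1-10)\,\Psi_2(u_3-10),\\
 g_3(u)&=-2\,\beta_3\Big(\frac{u_1-1}\theta\Big)\,\Psi_3\Big(\frac{u_2+1}\theta\Big).
\end{aligned}
\end{equation}
The number $K=\|\nabla g_2\|_\infty$ does not depend on $\delta_1$, $\delta_3$ or $\theta$. We fix first $\delta_1$ and then $\delta_3$, together with the corresponding profiles, so that
\begin{equation}\label{deltas}
 12K\delta_1\le\tfrac14,\qquad 6K\big(1+\|\Phi_1'\|_\infty\big)\delta_3\le\tfrac14.
\end{equation}

The function $g_i$ does not depend on $u_i$, and it is supported in the cylinder $Z_i$, where
\begin{align*}
 Z_1&=\{|u_2-1|\le21\theta,\ |u_3-1|\le\theta\},\\
 Z_2&=\{|u_1-10|\le\tfrac1{16},\ |u_3-10|\le\tfrac{65}{16}\},\\
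 Z_3&=\{|u_1-1|\le\theta,\ |u_2+1|\le31\theta\}.
\end{align*}
These cylinders are pairwise disjoint. At each $u\in\R^3$ the matrix $Dg(u)$ therefore has at most one nonzero row, and its diagonal vanishes. With $f_i(u)=\lambda_iu_i+g_i(u)$ it follows that
\begin{equation}\label{spectrum}
 \det\big(\lambda I-Df(u)\big)=(\lambda+1)\lambda(\lambda-1)\qquad\text{for all }u\in\R^3.
\end{equation}
Hence \eqref{sys} is strictly hyperbolic and totally linearly degenerate on $\R^3$.

Next we describe the configuration that will reproduce itself. Let $\Sigma=[-30,\frac14]\times\R$. At points of $\Sigma$ with $|x|\le30$, all three labels lie in $[-60,60]$.

\begin{definition}\label{def:adm}
Let $c\in\R^3$, $p>0$ and $\kappa\ge0$. A smooth free wave $\bar u=(A(a),Y(y),B(b))$ is \textup{$(c,p,\kappa)$-admissible} if the following conditions hold.
\begin{enumerate}
\item[(i)] The functions $A-\Phi_1$, $Y$ and $B-\Phi_3$ have $C^2$ norm at most $10^{-3}$ on $[-60,60]$.
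\item[(ii)] Each of the following functions has $C^2$ norm at most $\kappa$:
\begin{gather*}
 A-c_1\ \text{ and }\ B-c_3\ \text{ on }[-\tfrac18,\tfrac18],\qquad Y-c_2\ \text{ on }[-2,2],\\
 A(a)-c_1-pa\ \text{ and }\ B(b)-c_3-b/p\ \text{ on }[\tfrac34,16].
\end{gather*}
\item[(iii)] $g(\bar u)=0$ at all points of $\Sigma$ with $|x|\ge30$.
\end{enumerate}
\end{definition}

In the next three subsections $\bar u$ is $(c,p,\kappa)$-admissible and
\begin{equation*}
 \eps=|c|+|p-1|+\kappa\le\eps_0,
\end{equation*}
where $\eps_0$ is a small constant. The constants in $O(\cdot)$ depend only on the functions $\beta_i$ and $\phi_i$. In particular, they do not depend on $\theta$.

\subsection{Emission along stationary characteristics}\label{sub:2}
Let $\Gamma_2=g_2(\bar u)$ on $\Sigma$, extended by zero. By (i), (iii) and \eqref{Phi}, it is supported in the four rectangles
\begin{equation*}
 I\times J,\qquad I'\times J,\qquad I\times J',\qquad I'\times J'
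\end{equation*}
of the $(a,b)$ plane. Here $I=[9.9,10.1]$ and $J=[5.9,14.1]$, while $I'$ and $J'$ are the flanks of $\Phi_1$ and $\Phi_3$. All four rectangles lie in $-26\le t\le-7$. On them $y$ belongs to the pairwise disjoint intervals
\begin{equation}\label{shadows}
 [-4.2,4.2],\qquad[-14.3,-5.8],\qquad[19.8,20.3],\qquad[9.8,10.2],
\end{equation}
respectively. Let $e_2$ be the $2$-wave emitted by $\Gamma_2$, and set
\begin{equation*}
 v=\bar u+(0,e_2,0).
\end{equation*}
Since $g_2$ does not depend on the second component, $g_2(v)=\Gamma_2$ on $\Sigma$.

Only the first rectangle is wanted, and we show that the others stay below the threshold. A stationary characteristic spends a time of at most $3\delta_1$ in $I'\times J$, where $|\partial_b\Gamma_2|\le2K$. It spends a time of at most $3\delta_3$ in $I\times J'$ or $I'\times J'$, where $|\partial_a\Gamma_2|\le K(1+\|\Phi_1'\|_\infty)$. Thus \eqref{weak} and \eqref{deltas} show that, at every point of $\Sigma$ with $|x|\le30$ and $\Gamma_2=0$,
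\begin{equation}\label{threshold}
 |v_2|\le\tfrac12\qquad\text{unless}\qquad|y|\le4.2\ \text{ and }\ a\le10.1.
\end{equation}

Now let $E_2$ be the profile \eqref{profiles} emitted by the first rectangle alone. By (ii) there are $a_0,b_0=10+O(\eps)$ with $A(a_0)=B(b_0)=10$. Substituting $a=a_0-s$, we obtain
\begin{equation*}
 E_2(b_0-a_0+z)=\frac d{dz}\int_{-1}^1\beta_2(F(s))\,\Psi_2(G(z-s))\,ds,
\end{equation*}
where $F(s)=10-A(a_0-s)$ and $G(s)=B(b_0+s)-10$, and where $\Psi_2\circ G$ is set to zero outside $[-5,5]$. In $C^2$ we have $F=ps+O(\kappa)$ and $G=s/p+O(\kappa)$. Hence Proposition~\ref{prop:conv} applies with $\mu=p$ and $\nu=1/p$. For small $\eps_0$ it shows that $Y^+=Y+E_2$ satisfies
\begin{gather}
 \|Y^+-\Phi_2\|_{C^2[-5,5]}\le2\cdot10^{-3},\qquad\|Y^+-\Phi_2\|_{C^2[-2,2]}=O(\eps),\label{Y1}\\
 \|Y^+-c_2\|_{C^2[-1/8,1/8]}=O(\kappa),\label{Y2}\\
 (Y^+)'=p^{-3}+O(\kappa),\qquad(Y^+)''=O(\kappa)\qquad\text{for }\tfrac34\le|y|\le2.\label{Y3}
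\end{gather}
Note that $v_2=Y^+(y)$ wherever $|y|\le5$ and $a<9.9$.

\subsection{Emission along backward and forward characteristics}\label{sub:13}
Let $\Gamma_1=g_1(v)$ and $\Gamma_3=g_3(v)$ on $\Sigma$, extended by zero. Both vanish for $|x|\ge30$, because there $v=\bar u$. We locate their supports.

Suppose that $v\in Z_1$ at a point of $\Sigma$ with $|x|\le30$. Then $v\notin Z_2$, so $\Gamma_2=0$. By \eqref{threshold} we have $|y|\le4.2$ and $a\le10.1$, and hence $b\le14.3$. This excludes the flank of $B$, so $|B(b)-1|\le\theta$ forces $|b-1|\le0.01$. Therefore $a\le5.3$ and $v_2=Y^+(y)$. Since $t=\frac12y-b\le\frac14$, we also have $y\le2.6$. This excludes the flank of $Y^+$, and \eqref{Y1} gives $|y-1|\le0.04$.

Suppose instead that $v\in Z_3$. Again $|y|\le4.2$ and $a\le10.1$, so $|a-1|\le0.01$ and $v_2=Y^+(y)$. From $t=-a-\frac12y\le\frac14$ we get $y\ge-2.6$, and hence $|y+1|\le0.04$.

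Thus $\Gamma_1$ and $\Gamma_3$ are smooth and supported near $(t,x)=(-\frac12,\frac12)$ and $(-\frac12,-\frac12)$, respectively. Both supports lie in $t<-\frac14$. Define $a_1,b_1=1+O(\eps)$ and $y_\pm=\pm1+O(\eps)$ by
\begin{equation*}
 A(a_1)=B(b_1)=1,\qquad Y^+(y_\pm)=\pm1,
\end{equation*}
and put
\begin{equation*}
 a_*=b_1-y_+=O(\eps),\qquad b_*=a_1+y_-=O(\eps).
\end{equation*}
We take $\eps_0$ so small that $|a_*|,|b_*|\le0.01$. On the supports just found, the slopes of the relevant profiles are at least $0.99$. The $1$-wave $e_1$ emitted by $\Gamma_1$ and the $3$-wave $e_3$ emitted by $\Gamma_3$ are therefore supported in the half strips
\begin{equation*}
 S_1=\{|a-a_*|\le21\theta,\ b\le1.1\},\qquad S_3=\{|b-b_*|\le31\theta,\ a\le1.1\},
\end{equation*}
respectively. Set
\begin{equation}\label{u}
 u=\bar u+(e_1,e_2,e_3).
\end{equation}
By construction, $(\partial_t+\lambda_i\partial_x)u_i=-\partial_xg_i(v)$ on $\Sigma$. We claim that
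\begin{equation}\label{same}
 g(u)=g(v)\qquad\text{on }\Sigma\setminus(S_1\cap S_3).
\end{equation}

Outside $S_1\cup S_3$ we have $u=v$. On $\Sigma\cap S_1$ we have $-0.6\le y\le1.2$ and $-0.6\le b\le1.1$, so $v_2\ge-0.7$ and $v_3\le2$. If the point is not in $S_3$, then $u$ and $v$ differ only in the first component. Hence neither of them lies in $Z_2\cup Z_3$, and $g_1(u)=g_1(v)$. Similarly, $v_2\le0.7$ and $v_1\le2$ on $\Sigma\cap S_3$. If the point is not in $S_1$, then neither $u$ nor $v$ lies in $Z_1\cup Z_2$, and $g_3(u)=g_3(v)$. This proves \eqref{same}.

Consequently, $u$ solves \eqref{sys} on $\Sigma\setminus(S_1\cap S_3)$. If $(t_*,x_*)$ denotes the point with labels $(a_*,b_*)$, then
\begin{equation}\label{cross}
 S_1\cap S_3\subset\{|t-t_*|\le26\theta,\ |x-x_*|\le26\theta\}.
\end{equation}

It remains to find the shape of the two new waves. We substitute $b=b_1+\theta s$ in the formula \eqref{profiles} for $E_1$, and $a=a_1+\theta s$ in the one for $E_3$. In the notation of Proposition~\ref{prop:conv} this gives
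\begin{equation*}
 E_1(a_*+\theta z)=\mathcal E_1[F_1,G_1](z),\qquad E_3(b_*+\theta z)=\mathcal E_3[F_3,G_3](z),
\end{equation*}
where
\begin{align*}
 F_1(s)&=\frac{B(b_1+\theta s)-1}\theta,&G_1(s)&=\frac{1-Y^+(y_+-\theta s)}\theta,\\
 F_3(s)&=\frac{A(a_1+\theta s)-1}\theta,&G_3(s)&=\frac{1+Y^+(y_-+\theta s)}\theta.
\end{align*}
These functions vanish at $s=0$. By (ii) and \eqref{Y3}, their second derivatives are $O(\theta\kappa)$ on $[-31,31]$. Their slopes $\mu_i=F_i'(0)$ and $\nu_i=G_i'(0)$ satisfy
\begin{equation*}
 \mu_1=p^{-1}+O(\kappa),\qquad\mu_3=p+O(\kappa),\qquad\nu_1,\nu_3=p^{-3}+O(\kappa).
\end{equation*}
Proposition~\ref{prop:conv} now yields, for $i=1,3$ and in $C^2(\R)$,
\begin{equation}\label{new}
 \mathcal E_i[F_i,G_i]=H_i+O(\theta\kappa),\qquad H_i=\Phi_i+O(\eps).
\end{equation}
Here $H_i=0$ on $[-\frac16,\frac16]$ and $H_i(z)=k_iz$ on $[\frac23,19]$, with
\begin{equation}\label{k}
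 k_1=\frac{\nu_1^2}{\mu_1}=p^{-5}+O(\kappa),\qquad k_3=\frac{\nu_3^2}{\mu_3}=p^{-7}+O(\kappa).
\end{equation}

\subsection{Renewal of the configuration}
For $|t|\le\frac14$ all three sources vanish, so $u$ coincides there with a free wave $u^+$. Its first and third profiles are $A+E_1$ and $B+E_3$. By \eqref{shadows}, its second profile equals $Y^+$ on $[-5,5]$. Put
\begin{equation*}
 \sigma=(k_1k_3)^{-1/2}=1+O(\eps),\qquad\theta_*=\sigma\theta,\qquad
 \tilde u(t,x)=u^+(t_*+\theta_*t,\,x_*+\theta_*x),
\end{equation*}
and take $\eps_0$ so small that $|\sigma-1|\le0.01$. Define
\begin{equation*}
 \tilde c=\big(A(a_*),\,Y^+(b_*-a_*),\,B(b_*)\big),\qquad\tilde p=\sigma k_1=(\sigma k_3)^{-1}.
\end{equation*}
Then $\tilde c=c+O(\kappa)$ by (ii) and \eqref{Y2}, and $\tilde p=\sqrt{k_1/k_3}=p+O(\kappa)$ by \eqref{k}.

The new labels in $[-60,60]$ correspond to old labels in $[-\frac18,\frac18]$. There $A$, $Y^+$ and $B$ are constant up to $O(\kappa)$ in $C^2$. By \eqref{new}, the profiles of $\tilde u$ are therefore
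\begin{equation*}
 \tilde c_1+H_1(\sigma a),\qquad\tilde c_2,\qquad\tilde c_3+H_3(\sigma b),
\end{equation*}
up to errors $O(\theta\kappa)$ in $C^2[-60,60]$.

We now fix $\theta$ so small that these errors are at most $\kappa/2$. Then $\tilde u$ satisfies (ii) with the parameters $(\tilde c,\tilde p,\kappa/2)$. Its profiles differ from $(\Phi_1,0,\Phi_3)$ by $O(\eps)$ in $C^2[-60,60]$, so (i) holds when $\eps_0$ is small. Finally, \eqref{same} shows that $g(u^+)=0$ for $|t|\le\frac14$ outside $S_1\cap S_3$, and (iii) follows from \eqref{cross}.

The waves $e_i$ vanish on $\Sigma$ for $|x|\ge11$. By (i) and \eqref{Y1} the sources are bounded in $C^2$, so the $e_i$ are bounded in $C^1$, by a constant that is fixed now that $\theta$ is. We have proved the following.

\begin{proposition}\label{prop:step}
There are positive constants $\theta\le10^{-3}$, $\eps_0$ and $C_0$ with the following property. Let $\bar u$ be $(c,p,\kappa)$-admissible with $|c|+|p-1|+\kappa\le\eps_0$. Then there are numbers $|t_*|,|x_*|\le0.01$ and $\theta_*\in[0.99\theta,1.01\theta]$, and a smooth function $u$ on $\Sigma$, such that
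\begin{itemize}
\item $u$ solves \eqref{sys} for $-30\le t\le t_*-30\theta_*$;
\item $u=\bar u$ if $t\le-26$ or $|x|\ge11$, and $|u|+|u_x|\le C_0$ if $|x|\le30$;
\item for $|t|\le\frac14$, $u$ equals a free wave $u^+$, and $u^+(t_*+\theta_*t,x_*+\theta_*x)$ is $(\tilde c,\tilde p,\kappa/2)$-admissible with $|\tilde c-c|+|\tilde p-p|\le C_0\kappa$.
\end{itemize}
\end{proposition}

Iteration gives the main result. We keep $t=-30$ as the initial time.

\begin{theorem}[Wave breaking with constant characteristic speeds]\label{thm:main}
Let $f(u)=(-u_1,0,u_3)+g(u)$, with $g$ given by \eqref{g} and $\theta$ as in Proposition~\ref{prop:step}. Then \eqref{CL} is strictly hyperbolic and totally linearly degenerate on $\R^3$, with speeds $-1,0,1$. Let
\begin{equation*}
 U(x)=\big(\Phi_1(30-x),\,0,\,\Phi_3(30+x)\big)\in C_c^\infty(\R;\R^3).
\end{equation*}
There are $\kappa_0,C>0$ such that the following holds for every smooth $u_0$ with bounded derivatives and $\|u_0-U\|_{C^2(\R)}\le\kappa_0$. The classical solution with $u(-30,\cdot)=u_0$ is smooth on $[-30,T)\times\R$ for some $T\in(-1,1)$, and
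\begin{equation}\label{rate}
 \|u(t)\|_\infty\le C,\qquad\frac1{C(T-t)}\le\|u_x(t)\|_\infty\le\frac C{T-t}\qquad\text{for }-30\le t<T.
\end{equation}
The total variation of $u(t,\cdot)$ on $[-20,20]$ tends to infinity as $t\to T$. Moreover, there is a point $X$ such that $u$ extends smoothly to $t=T$ for $x\ne X$, and $u$ has no limit at $(T,X)$.
\end{theorem}

\begin{proof}
The first assertion is \eqref{spectrum}. Let $\bar u^0$ be the free wave that equals $u_0$ at $t=-30$. For $\kappa_0\le10^{-3}$ it satisfies (i) and (ii) with the parameters $(0,1,\kappa_0)$. Its second component is small, so it never meets $Z_1\cup Z_3$. It can meet $Z_2$ only where $0\le a\le21$ and $0\le b\le31$, which implies $|x|\le16$. Hence (iii) holds too.

Assume also that $(2C_0+1)\kappa_0\le\eps_0$, and apply Proposition~\ref{prop:step} repeatedly. After $m$ steps the parameters $(c^m,p_m,\kappa_m)$ satisfy
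\begin{equation*}
 \kappa_m=2^{-m}\kappa_0,\qquad|c^m|+|p_m-1|\le C_0\sum_{j<m}\kappa_j\le2C_0\kappa_0,
\end{equation*}
so the proposition can always be applied once more.

The system is invariant under translations and dilations of $(t,x)$. In the original variables, step $m$ has a center $(\tau_m,x_m)$ and a length scale $\ell_m$, where $(\tau_0,x_0,\ell_0)=(0,0,1)$ and
\begin{equation*}
 |\tau_{m+1}-\tau_m|,\ |x_{m+1}-x_m|\le0.01\,\ell_m,\qquad0.99\,\theta\le\frac{\ell_{m+1}}{\ell_m}\le1.01\,\theta.
\end{equation*}
The centers converge to a point $(T,X)$, with $|T-\tau_m|,|X-x_m|\le0.02\,\ell_m$. The times $t_m=\tau_m-30\ell_m$ increase to $T$.

Step $m$ provides a smooth function $u^m$ on $[t_m,\tau_m+\frac14\ell_m]\times\R$, which contains $[t_m,T]\times\R$. It solves \eqref{sys} for $t_m\le t\le t_{m+1}$. Near $t=t_{m+1}$, both $u^m$ and $u^{m+1}$ equal the same free wave. Setting $u=u^m$ for $t_m\le t\le t_{m+1}$ therefore defines a smooth solution on $[-30,T)\times\R$.

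By the second point of Proposition~\ref{prop:step}, $u^m$ differs from $u^{m-1}$ only for $|x-x_m|\le11\ell_m$, and there $|u^m|\le C_0$ and $|u^m_x|\le C_0/\ell_m$. By induction, $|u^m|\le C$ and $|u^m_x|\le C/\ell_m$ on $[t_m,T]\times\R$. In particular, $u$ is the unique classical solution. It also follows that $u$ extends smoothly to $t=T$ away from $X$.

In the labels of step $m$, this step and all later ones change the first component only where $|a|\le\frac18$. The part $1\le a\le16$ of its ramp is thus present at every time $t\in[t_m,T)$. On it $|\partial_xu_1|\ge1/(2\ell_m)$, and $u_1$ varies by at least $14$. Since
\begin{equation*}
 29\,\ell_{m+1}\le T-t\le31\,\ell_m\qquad\text{for }t_m\le t\le t_{m+1},
\end{equation*}
we obtain \eqref{rate}. Finally, these pieces of ramp are disjoint for different $m$, and the $m$th one lies within a distance $C\ell_m$ of $(T,X)$. Hence the total variation is at least $14m$ for $t\ge t_m$, and $u$ has no limit at $(T,X)$.
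\end{proof}

\subsection{Remark}
The characteristics of each family are parallel straight lines, so no focusing takes place. Nevertheless, \eqref{rate} is the blow-up rate of a Riccati equation. Slopes of size $1/\ell_m$ are multiplied by a fixed factor in a time of order $\ell_m$, and so the three families together play the role of the missing term $w_i^2$ in \eqref{John}.

The stationary characteristic $x=X$ crosses the $m$th ramp of $u_1$ in a time of order $\ell_m$. This contributes an amount of order $1/\ell_m$ to the integral in Lemma~\ref{lem:flux}, which therefore diverges, as it must.

\section{Examples}\label{sec:examples}

We give two further examples. The first is the exactly self-similar case of Theorem~\ref{thm:main}, which we use to treat several space dimensions. The second shows that a finite flux of entropy through the characteristics does not control the total variation.

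\subsection{A discretely self-similar solution}
Let $u^*$ be the solution with $u_0=U$. In this case $\eps=0$ at every step, so $a_*=b_*=0$ and $\theta_*=\theta$. Hence $(T,X)=(0,0)$ and
\begin{equation*}
 u^*_1(0,x)=\sum_{m\ge0}\Phi_1(-x/\theta^m),\qquad u^*_3(0,x)=\sum_{m\ge0}\Phi_3(x/\theta^m).
\end{equation*}
The terms of each sum have disjoint supports.

Majda's conjecture is stated for any number $d$ of space variables. Consider
\begin{equation*}
 u_t+\partial_{x_1}f(u)=0,\qquad x=(x_1,x')\in\R^d.
\end{equation*}
Its speeds in the direction $\omega$ are the constants $\lambda_i\omega_1$. It has the smooth Friedrichs symmetrizer $\sum_i\Pi_i^T\Pi_i$, where $\Pi_i(u)$ are the spectral projections of $Df(u)$.

Extend $u^*$ to $t\le-30$ as a free wave. There $a+b\ge60$, so at most one component of $u^*$ is nonzero at each point. Therefore $g(\chi u^*)=0$ for $t\le-30$ and every number $\chi$. Now choose $\chi\in C_c^\infty(\R^{d-1})$ with $\chi=1$ near $0$. Choose also a smooth $\tau\colon\R^{d-1}\to[0,30]$ with $\tau(0)=0$ and with $\tau=30$ wherever $\chi\ne1$. Then
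\begin{equation*}
 u(t,x)=\chi(x')\,u^*\big(t-\tau(x'),x_1\big)
\end{equation*}
is a smooth bounded solution for $-30\le t<0$. Its data lie in $C_c^\infty(\R^d)$, and its gradient blows up at $t=0$. By adding decoupled transport equations with new speeds, we obtain counterexamples for every $n\ge3$ and $d\ge1$.

\subsection{Blow-up of the total variation with a strictly convex entropy}
For $s\in\R$ let
\begin{equation*}
 M(s)=\begin{pmatrix}6-3s&-2s\\-2s&s-2\end{pmatrix},\qquad
 N(s)=\begin{pmatrix}s-2&2s\\2s&6-3s\end{pmatrix}.
\end{equation*}
Both matrices have determinant $-3(2-s)^2-4s^2<0$. For $v\in\R^2$ put
\begin{equation*}
 P(v)=M(v_2)+N(v_1),\qquad Q(v)=M(v_2)-N(v_1).
\end{equation*}
Since $P$ is affine, the set $\mathcal V$ on which $P(v)$ is positive definite is open and convex. For $(v,\zeta)\in\mathcal V\times\R^2$ we write $z=P(v)^{-1}\zeta$, and consider
\begin{equation}\label{four}
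 \partial_tv_1-\partial_xv_1=0,\qquad\partial_tv_2+\partial_xv_2=0,\qquad\partial_t\zeta+\partial_x\big(Q(v)z\big)=0.
\end{equation}

The Jacobian of this system is block triangular. Its eigenvalues are $\pm1$ and the roots $\lambda_\pm(v)$ of $\det(Q-\lambda P)$. This quadratic has a positive leading coefficient, and it is negative at $\lambda=\pm1$ because $Q-P=-2N$ and $Q+P=2M$. Hence
\begin{equation*}
 \lambda_-(v)<-1<1<\lambda_+(v).
\end{equation*}
The eigenvectors for $\lambda_\pm(v)$ have no $v$ component, so all four fields satisfy \eqref{LD}.

The equations for $v$ imply $\partial_tP+\partial_xQ=0$. If $z$ is Lipschitz continuous, the equation for $\zeta$ is therefore equivalent to $Pz_t+Qz_x=0$. By the symmetry of $P$ and $Q$, it then follows that $\eta_t+q_x=0$, where
\begin{equation*}
 \eta=\tfrac12z^TPz+\tfrac12|v|^2,\qquad q=\tfrac12z^TQz+\tfrac12(v_2^2-v_1^2).
\end{equation*}
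This holds in the sense of distributions even if $v$ has jumps. Since $P$ is affine, the second derivative of $\eta$ in a direction $(\dot v,\dot\zeta)\ne0$ is
\begin{equation*}
 (\dot\zeta-\dot Pz)^TP^{-1}(\dot\zeta-\dot Pz)+|\dot v|^2>0,\qquad\dot P=DP\,\dot v.
\end{equation*}
So $\eta$ is a strictly convex entropy.

For $-1\le t<0$, let $v_1$ be the indicator function of $\{x>-t\}$ and $v_2$ that of $\{x<t\}$. These are two contact discontinuities, which meet at the origin. Between them $P=4I$ and $Q=\diag(8,-8)$. In the left and the right outer region we have, respectively,
\begin{align*}
 P&=\begin{pmatrix}1&-2\\-2&5\end{pmatrix},&Q&=\begin{pmatrix}5&-2\\-2&-7\end{pmatrix},&(Q+3P)\begin{pmatrix}1\\1\end{pmatrix}&=0,\\
 P&=\begin{pmatrix}5&2\\2&1\end{pmatrix},&Q&=\begin{pmatrix}7&-2\\-2&-5\end{pmatrix},&(Q-3P)\begin{pmatrix}-1\\1\end{pmatrix}&=0.
\end{align*}
In particular, all three values of $v$ belong to $\mathcal V$.

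Let $\vartheta(s)=\frac\pi2\log_3s$ and $s_\pm=\frac14(\pm x-3t)$, and take $\chi\in C_c^\infty(\R)$ with $\chi=1$ on $[0,1]$. Define
\begin{equation}\label{z}
 z(t,x)=\begin{cases}
 \chi(s_-)\cos\vartheta(s_-)\,(1,1),&x\le t,\\
 \big(\cos\vartheta(x-2t),\ \sin\vartheta(-x-2t)\big),&|x|\le-t,\\
 \chi(s_+)\sin\vartheta(s_+)\,(-1,1),&x\ge-t.
 \end{cases}
\end{equation}

\begin{theorem}[Blow-up of the total variation]\label{thm:entropy}
The system \eqref{four} is strictly hyperbolic and totally linearly degenerate on the convex set $\mathcal V\times\R^2$, and it has a strictly convex entropy. The pair $(v,P(v)z)$, with $z$ given by \eqref{z}, is a weak solution on $[-1,0)\times\R$. It conserves the entropy and takes values in a compact subset of $\mathcal V\times\R^2$. It is the only bounded weak solution with its data at $t=-1$. Its total variation is finite for every $t<0$ and tends to infinity as $t\to0$.
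\end{theorem}

\begin{proof}
The properties of the system were shown above. In each of the three regions, \eqref{z} solves $Pz_t+Qz_x=0$. Since $\vartheta(3s)=\vartheta(s)+\frac\pi2$, the middle expression equals $\cos\vartheta(s)\,(1,1)$ at $x=t=-s$, and $\sin\vartheta(s)\,(-1,1)$ at $x=-t=s$. Thus $z$ is bounded and locally Lipschitz continuous for $t<0$, and we have a weak solution that conserves the entropy.

For fixed $t<0$ the solution is piecewise smooth and constant for large $|x|$, so its total variation is finite. In the left region $s_-$ runs through all of $[|t|,1]$. The total variation is therefore at least $\log_3(1/|t|)-1$.

For uniqueness, note that $v$ is determined by linear transport. In each of the three regions, a bounded weak solution $z$ is a sum of two traveling waves. Their speeds differ from $\pm1$, so $z$ has traces on the two interfaces. There the Rankine--Hugoniot conditions read $N(0)[z]=0$ and $M(0)[z]=0$, and hence $z$ has no jump. The two waves leaving $x=t$ have the independent polarizations $(1,1)$ and $(1,0)$. Those leaving $x=-t$ have the independent polarizations $(-1,1)$ and $(0,1)$. At each interface the incoming waves therefore determine the outgoing ones. Tracing back from any point with $t<0$, one reaches the initial line after finitely many reflections, so the data determine $z$.
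\end{proof}

At each reflection a wave is compressed by a factor of three and keeps one third of its energy $\frac12\int z^TPz\,dx$. The flux of this energy through the two contacts is finite, but the amplitude does not decay, and infinitely many oscillations of the same height are sent out before the contacts meet.

\appendix

\section{A convolution estimate}

Fix $i\in\{1,2,3\}$. Let $\mu,\nu\in[0.999,1.001]$, and let $F$ and $G$ satisfy
\begin{equation}\label{FG}
 \|F-\mu s\|_{C^2[-1,1]}+\|G-\nu s\|_{C^2[-L_i-1,L_i+1]}\le\rho\le10^{-3}.
\end{equation}
Then $\beta_i\circ F$ and $\Psi_i\circ G$ vanish near the ends of these intervals. We extend them by zero and put
\begin{equation*}
 \mathcal E_i[F,G]=\big((\beta_i\circ F)*(\Psi_i\circ G)\big)'.
\end{equation*}

\begin{proposition}\label{prop:conv}
Assume \eqref{FG}, and let
\begin{equation*}
 H(z)=\nu\int\beta_i(\mu s)\,\phi_i\big(\nu(z-s)\big)\,ds.
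\end{equation*}
Then, with $C$ depending only on $\beta_i$ and $\phi_i$,
\begin{equation*}
 \|\mathcal E_i[F,G]-H\|_{C^2(\R)}\le C\rho,\qquad\|H-\Phi_i\|_{C^2(\R)}\le C\big(|\mu-1|+|\nu-1|\big).
\end{equation*}
Moreover, $H(z)=0$ for $|z|\le\frac16$, and $H(z)=\nu^2z/\mu$ for $\frac23\le|z|\le L_i-1$.
\end{proposition}

\begin{proof}
Write $\alpha=\beta_i\circ F$ and $\psi=\Psi_i\circ G$, and let $\alpha_0(s)=\beta_i(\mu s)$ and $\psi_0(s)=\Psi_i(\nu s)$. By the chain rule, $\alpha-\alpha_0$ and $\psi-\psi_0$ are $O(\rho)$ in $C^2(\R)$. We have
\begin{equation*}
 \mathcal E_i[F,G]-H=(\alpha-\alpha_0)'*\psi+\alpha_0'*(\psi-\psi_0).
\end{equation*}
Letting up to two more derivatives fall on the second factors gives the first estimate. The second estimate holds because $H$ is smooth in $(\mu,\nu,z)$, is supported in $|z|\le L_i+1$, and equals $\Phi_i$ for $\mu=\nu=1$.

In the integral defining $H$ we have $|s|\le0.063$. If $|z|\le\frac16$, then $|\nu(z-s)|<\frac14$, and the integrand vanishes. If $\frac23\le|z|\le L_i-1$, then $\frac12\le|\nu(z-s)|\le L_i$, so $\phi_i(\nu(z-s))=\nu(z-s)$. Since $\beta_i$ is even and has integral one, it follows that $H(z)=\nu^2z/\mu$.
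\end{proof}

\begin{thebibliography}{99}

\bibitem{BJ} P. Baiti and H. K. Jenssen, \emph{Blowup in $L^\infty$ for a class of genuinely nonlinear hyperbolic systems of conservation laws}, Discrete Contin. Dynam. Systems \textbf{7} (2001), 837--853.

\bibitem{BW} \"A. Baumeler and S. Wolf, \emph{The space of logically consistent classical processes without causal order}, New J. Phys. \textbf{18} (2016), 013036.

\bibitem{Brenier} Y. Brenier, \emph{Hydrodynamic structure of the augmented Born--Infeld equations}, Arch. Ration. Mech. Anal. \textbf{172} (2004), 65--91.

\bibitem{Bressan88} A. Bressan, \emph{Contractive metrics for nonlinear hyperbolic systems}, Indiana Univ. Math. J. \textbf{37} (1988), 409--421.

\bibitem{Bressan11} A. Bressan, \emph{Open questions in the theory of one dimensional hyperbolic conservation laws}, in Nonlinear Conservation Laws and Applications, IMA Vol. Math. Appl. 153, Springer, 2011.

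\bibitem{BCZ} A. Bressan, G. Chen and Q. Zhang, \emph{On finite time BV blow-up for the $p$-system}, Comm. Partial Differential Equations \textbf{43} (2018), 1242--1280.

\bibitem{GG} S. T. Galtung and K. Grunert, \emph{Wave breaking for the nonlinear variational wave equation}, arXiv:2502.19889.

\bibitem{Jenssen} H. K. Jenssen, \emph{Blowup for systems of conservation laws}, SIAM J. Math. Anal. \textbf{31} (2000), 894--908.

\bibitem{John} F. John, \emph{Formation of singularities in one-dimensional nonlinear wave propagation}, Comm. Pure Appl. Math. \textbf{27} (1974), 377--405.

\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, \emph{A nonlinear instability for $3\times3$ systems of conservation laws}, Comm. Math. Phys. \textbf{162} (1994), 47--59.

\bibitem{Krupa} S. G. Krupa, \emph{Finite time BV blowup for Liu-admissible solutions to $p$-system via computer-assisted proof}, preprint, 2024.

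\bibitem{Lax} P. D. Lax, \emph{Development of singularities of solutions of nonlinear hyperbolic partial differential equations}, J. Math. Phys. \textbf{5} (1964), 611--613.

\bibitem{LPYZ} T.-T. Li, Y.-J. Peng, Y.-F. Yang and Y. Zhou, \emph{Mechanism of the formation of singularities for quasilinear hyperbolic systems with linearly degenerate characteristic fields}, Math. Methods Appl. Sci. \textbf{31} (2008), 193--227.

\bibitem{LZK} T.-T. Li, Y. Zhou and D.-X. Kong, \emph{Weak linear degeneracy and global classical solutions for general quasilinear hyperbolic systems}, Comm. Partial Differential Equations \textbf{19} (1994), 1263--1317.

\bibitem{Majda} A. Majda, \emph{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}, Appl. Math. Sci. 53, Springer, 1984.

\bibitem{NS} W. Neves and D. Serre, \emph{Ill-posedness of the Cauchy problem for totally degenerate system of conservation laws}, Electron. J. Differential Equations (2005), No. 124.

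\bibitem{Qu} P. Qu, \emph{Mechanism of singularity formation for quasilinear hyperbolic systems with linearly degenerate characteristic fields}, J. Differential Equations \textbf{251} (2011), 2066--2081.

\bibitem{RS} B. L. Rozhdestvenskii and A. D. Sidorenko, \emph{Impossibility of the ``gradient catastrophe'' for slightly non-linear systems}, USSR Comput. Math. Math. Phys. \textbf{7} (1967), no. 5, 282--287.

\bibitem{Tao} T. Tao, \emph{Finite time blowup for an averaged three-dimensional Navier--Stokes equation}, J. Amer. Math. Soc. \textbf{29} (2016), 601--674.

\bibitem{Young} R. Young, \emph{Exact solutions to degenerate conservation laws}, SIAM J. Math. Anal. \textbf{30} (1999), 537--558.

\end{thebibliography}

\end{document}
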